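\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{}
\renewcommand{\theassumption}{H\arabic{assumption}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
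\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title[Eyring--Kramers law for the SK model]{The Eyring--Kramers law for the Sherrington--Kirkpatrick model with ferromagnetic interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Glauber dynamics of the Sherrington--Kirkpatrick spin glass with a ferromagnetic interaction of arbitrary strength, in a uniform or finitely valued external field. The dynamics is metastable and does not reduce to a Markov chain for finitely many order parameters. For disorder strength $\beta<1/2$ and a nondegenerate replica symmetric free energy, we prove that the generator has one exponentially small eigenvalue for each local minimum of this free energy. We compute all these eigenvalues, and the mean transition times between the phases, up to a factor $1+o(1)$. The barriers depend on the disorder. The prefactors are deterministic and contain a growth rate which solves a Grote--Hynes equation for the response function of the spin glass. The bound $\beta<1/2$ enters only through a known Poincar\'e inequality, and the results hold for every $\beta<1$ for which that inequality holds.
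\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the bottom of the spectrum of the heat-bath Glauber dynamics for the Gibbs measure $\mu\propto e^{H}$ on $\{-1,1\}^N$, where
\begin{equation}\label{H}
H(\sigma)=\frac{\beta}{\sqrt N}\sum_{i<j}g_{ij}\sigma_i\sigma_j+\frac{\kappa N}{2}\,m(\sigma)^2+\sum_i\eta_i\sigma_i,
\qquad m(\sigma)=\frac1N\sum_i\sigma_i .
\end{equation}
The $g_{ij}$ are independent standard Gaussian variables, $\kappa>0$, and $\eta$ is an external field. This is the model of Sherrington and Kirkpatrick (SK) in its original form, with couplings of positive mean \cite{SK}. For $\beta<1<\kappa$ and small fields it has competing magnetized phases, and transitions between them take a time exponential in $N$.

Our starting point is the work of Di Ges\`u \cite{DG}, who derives the Eyring--Kramers formula for the discrete Witten Laplacian on $\varepsilon\mathbb Z^d$ by spectral methods. That operator describes those disordered mean field models whose dynamics projects to a Markov chain for $d$ order parameters. For \eqref{H} with $\beta>0$ no such projection is available. We therefore carry out the spectral analysis on the hypercube itself, where the dimension $N$ is also the inverse of the semiclassical parameter.

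\medskip
\noindent{\bf Brief description of the main results.}

\smallskip
\noindent
Let $f_N$ be the random free energy landscape given by the Hubbard--Stratonovich transform of the ferromagnetic term, and let $f$ be its replica symmetric limit. Suppose that $\beta<1/2$ and that $f$ is a Morse function with $n$ local minima. We show that the generator has exactly $n$ exponentially small eigenvalues, separated from the others by a gap of order one (Theorem~\ref{T1}). Up to factors $1+o(1)$ they are the eigenvalues of a chain on the minima, which leaves a minimum $z$ through an adjacent maximum $s$ at rate
\begin{equation}\label{EKintro}
\frac{\omega_N(s)}{2\pi}\sqrt{\frac{f''(z)}{|f''(s)|}}\;e^{-N\Delta_N}
\end{equation}
(Theorem~\ref{T2}). Here $\Delta_N$ is the corresponding barrier of $f_N$. The number $\omega_N(s)$ is deterministic and bounded away from $0$ and $\infty$. It is the solution of
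\[
\kappa\int_0^\infty e^{-\omega t}\,\E\cR_t\,dt=1,
\]
where $\cR_t$ is the equilibrium response function of the magnetization in the rapidly mixing SK model with $\kappa=0$ and field $\eta+\kappa s$. The transition times are asymptotically exponential, with the rates \eqref{EKintro} (Theorem~\ref{T3}).

The proof has the same two stages as in \cite{DG}: a rough lower bound on the $(n+1)$-th eigenvalue, and an accurate quasimode for each saddle. The new difficulty is that the magnetization is not the reaction coordinate. The correct coordinate is the resolvent of the spin glass generator applied to $m$, a nonlinear function of all spins and couplings. We prove that it behaves like a linear statistic with small coefficients. The proof couples an energy inequality in the Schatten $4$-norm with the observation that, given one sample of the Gibbs measure, the law of the disorder is strongly log-concave.

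\medskip
\noindent{\bf Connection to earlier work on disordered models.}

\smallskip
\noindent
Sharp metastability estimates for the random field Curie--Weiss model, the case $\beta=0$, were obtained in \cite{BEGK} for finitely valued fields and in \cite{BBI} for continuous ones. Random couplings of product form are treated sharply in \cite{BdHM}. For random graphs and other couplings of size $1/N$, the papers \cite{dHJ,BMP,BdHMPS} compare the transition time with that of the averaged model, up to polynomial or tight random factors. The couplings in \eqref{H} have size $N^{-1/2}$ and both signs. They change the free energy at leading order, so the averaged model is no longer a valid approximation.

The statics of \eqref{H} is studied in \cite{Chen,DK}. For the dynamics with $\kappa=0$, a spectral gap of order one in all external fields is known for $\beta<1/4$ \cite{EKZ} and, more recently, for $\beta<1/2$ \cite{Wang}. See \cite{BLO} for a range slightly beyond $1/2$ and \cite{OAI} for $\beta<1$ in zero field. Low-rank perturbations of rapidly mixing Ising models are analyzed in \cite{KLR,KLV}, from which we take the use of the Hubbard--Stratonovich decomposition to bound higher eigenvalues. Exponentially slow mixing for a spherical analogue of \eqref{H} is studied in \cite{GGY}. To our knowledge, no Eyring--Kramers prefactor has been established before for a model with SK interaction. The form of \eqref{EKintro} agrees with the physical theories of Langer \cite{Langer} and of Grote and Hynes \cite{GH}, with the spin glass in the role of a heat bath with memory.

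\medskip
\noindent{\bf Plan of the paper.} Section~\ref{S2} gives the setting and the results. Section~\ref{S3} contains the tools: derivative bounds for the spin glass semigroup, estimates on the landscape, a central limit theorem and Laplace asymptotics. Theorem~\ref{T1} is proved in Section~\ref{S4}, and Theorems~\ref{T2} and~\ref{T3} in Section~\ref{S5}.

\section{Precise setting and main results}\label{S2}

For a function $\phi$ on $\Sigma=\{-1,1\}^N$ let $\iota_j\phi$ be its composition with the flip of spin $j$, and put $\partial_j\phi=\frac12\sigma_j(\phi-\iota_j\phi)$. The $\partial_j$ commute, $\partial_j^2=0$, and
\begin{equation}\label{leib}
\iota_j=1-2\sigma_j\partial_j,\qquad \partial_j(\phi\phi')=\phi\,\partial_j\phi'+(\partial_j\phi)\,\iota_j\phi' .
\end{equation}
We write $\nabla\phi=(\partial_j\phi)_j$ and $\nabla^2\phi=(\partial_j\partial_k\phi)_{jk}$. For vectors, $|\cdot|$ and $|\cdot|_4$ are the $\ell^2$ and $\ell^4$ norms. For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_p$ the Schatten norm and $\circ$ the entrywise product. The symbols $\Pb,\E$ refer to the disorder $g$. Positive constants $c,C$ do not depend on $N$ or on time, and $N$ is always large.

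\subsection{Definition and basic properties of the generators}

Let $J$ be the symmetric matrix with zero diagonal and $J_{ij}=\beta g_{ij}/\sqrt N$ for $i<j$. Fix a probability measure $\rho$ on $\R$ with finite support. The fields $\eta_i$ are deterministic and lie in this support, and each value $y$ occurs with frequency $\rho(\{y\})+O(N^{-1/2})$. This includes uniform fields and, after conditioning, i.i.d.\ fields with law $\rho$.

Let $\mu=e^H/\cZ$ be the Gibbs measure of \eqref{H}. The generator and its Dirichlet form are
\[
L\phi=\sum_i\big(\mu(\phi\mid\sigma_k,\,k\ne i)-\phi\big),\qquad
\cE_\mu(\phi)=\sum_i\mu\big(\Var_\mu(\phi\mid\sigma_k,\,k\ne i)\big).
\]
The eigenvalues of $-L$, with multiplicity, are $0=\lambda_1<\lambda_2\le\dots$.

For $z\in\R$ let $\nu_z$ be the SK measure
\[
\nu_z(\sigma)=\cZ(z)^{-1}\exp\Big(\tfrac12\,\sigma\cdot J\sigma+\sum_i(\eta_i+\kappa z)\sigma_i\Big).
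\]
Put $h_i=(J\sigma)_i+\eta_i+\kappa z$, $b_i=\tanh h_i$ and $\theta_i=1-b_i^2$. The heat-bath generator of $\nu_z$ and its Dirichlet form are
\[
\cL_z=\sum_i(b_i-\sigma_i)\partial_i,\qquad
\cE_z(\phi,\phi')=\nu_z\big(\Gamma(\phi,\phi')\big),\qquad
\Gamma(\phi,\phi')=\sum_i\theta_i\,\partial_i\phi\,\partial_i\phi' .
\]
The same formulas describe $L$ and $\cE_\mu$ if $h_i$ is replaced by
\begin{equation}\label{shift}
h_i+\kappa(m-z)-\kappa\sigma_i/N .
\end{equation}
The random landscape is $f_N(z)=\frac\kappa2z^2-\frac1N\log\cZ(z)$. Its derivatives are
\[
f_N'(z)=\kappa\big(z-\nu_z(m)\big),\qquad f_N''(z)=\kappa\big(1-\kappa N\Var_{\nu_z}m\big).
\]
With $\Lambda(z)=e^{-Nf_N(z)}/\cZ$ we have
\begin{equation}\label{HS}
\frac{d\mu}{d\nu_z}=\Lambda(z)\,e^{\kappa N(m-z)^2/2},\qquad
\mu=\int\nu_z\,\varpi(dz),\qquad \varpi(dz)=\sqrt{\tfrac{\kappa N}{2\pi}}\,\Lambda(z)\,dz .
\end{equation}
Under the joint law $\nu_z(\sigma)\varpi(dz)$, the variable $z$ given $\sigma$ is Gaussian with mean $m(\sigma)$ and variance $1/(\kappa N)$.

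Let $\beta<1$, and let $\mathsf g$ be standard Gaussian and $\mathsf h$ be independent with law $\rho$. Define $q(z)$, $\fm(z)$ and $f$ by
\begin{equation}\label{RS}
\begin{gathered}
q=\mathsf E\tanh^2(\beta\sqrt q\,\mathsf g+\mathsf h+\kappa z),\qquad
\fm(z)=\mathsf E\tanh(\beta\sqrt{q(z)}\,\mathsf g+\mathsf h+\kappa z),\\
f'(z)=\kappa\big(z-\fm(z)\big),\qquad f(0)=0 .
\end{gathered}
\end{equation}
Since $|(\tanh^2)''|\le2$, the right side of the first equation is $\beta^2$-Lipschitz in $q$. Hence $q(z)$ is unique, $f$ is smooth and $f''$ is bounded.

\subsection{Assumptions and main results}

\begin{assumption}\label{H1}
We have $0\le\beta<1$, and there is $\gamma>0$ with the following property. The event $\cP$ that $-\cL_z$ has spectral gap at least $\gamma$ for all $z\in\R$ satisfies $\Pb(\cP^c)=O(N^{-k})$ for every $k$.
\end{assumption}

\begin{assumption}\label{H2}
The critical points of $f$ are nondegenerate.
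\end{assumption}

\begin{proposition}\label{Pwang}
If $\beta<1/2$, then \ref{H1} holds with any $\gamma\in(0,1-2\beta)$.
\end{proposition}

\begin{proof}
Let $\mathsf T_{ij}=\tanh J_{ij}$. By \cite[Theorem 1.2]{Wang} there are universal constants $\delta_0,C_0$ such that, if $\max|\mathsf T_{ij}|\le\delta_0$, then in every external field the gap is at least
\[
1-\max\{\|\mathsf T\|,\,2\|\mathsf T\circ\mathsf T\|\}-C_0\max_i\sum_j|\mathsf T_{ij}|^3 .
\]
Fix $\delta>0$. With probability at least $1-e^{-cN^{1/5}}$ we have $\|J\|\le2\beta+\delta$, $\max_i\sum_jJ_{ij}^2\le\beta^2+\delta$ and $\max|J_{ij}|\le N^{-2/5}$. The bound is then at least $1-2\beta-2\delta-o(1)$.
\end{proof}

Since $|\fm|<1$, under \ref{H2} the function $f$ has finitely many local minima $z_j$ and maxima $s_j$,
\[
z_1<s_1<z_2<\dots<s_{n-1}<z_n .
\]
We put $s_0=z_0=-\infty$ and $s_n=z_{n+1}=+\infty$.

\begin{theorem}\label{T1}
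Assume \ref{H1} and \ref{H2}. For every $\varepsilon>0$ there is $c>0$ such that, for all large $N$ and with probability at least $1-\varepsilon$,
\[
\lambda_n\le e^{-cN}\qquad\text{and}\qquad\lambda_{n+1}\ge c .
\]
\end{theorem}

Now let $n\ge2$. The heights of the wells and of the saddles are
\[
f_N^*(z_j)=\min_{[s_{j-1},s_j]}f_N,\qquad f_N^*(s_j)=\max_{[z_j,z_{j+1}]}f_N .
\]
For a local maximum $s$ of $f$ define the response function
\[
\cR_t=-N\frac{d}{dt}\Cov_{\nu_s}\big(m,e^{t\cL_s}m\big),
\]
and let $\omega_N(s)$ be the positive solution of
\begin{equation}\label{GH}
\kappa\int_0^\infty e^{-\omega t}\,\E\cR_t\,dt=1 .
\end{equation}
If $|j-k|=1$ and $s$ is the maximum between $z_j$ and $z_k$, put
\begin{equation}\label{rates}
r(j,k)=\frac{\omega_N(s)}{2\pi}\sqrt{\frac{f''(z_j)}{|f''(s)|}}\;\exp\Big(-N\big[f_N^*(s)-f_N^*(z_j)\big]\Big).
\end{equation}
Let $0=\ell_1<\ell_2\le\dots\le\ell_n$ be the eigenvalues of minus the generator of the chain on $\{1,\dots,n\}$ with these jump rates.

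\begin{theorem}\label{T2}
Assume \ref{H1} and \ref{H2}, and let $n\ge2$.
\begin{itemize}
\item[(i)] For each local maximum $s$ and large $N$, equation \eqref{GH} has exactly one positive solution. With $d=|f''(s)|/\kappa$,
\[
\gamma d\le\liminf\omega_N(s)\le\limsup\omega_N(s)\le\frac{\kappa d}{1+d}.
\]
\item[(ii)] For $k=2,\dots,n$ the ratio $\lambda_k/\ell_k$ tends to $1$ in probability.
\end{itemize}
\end{theorem}

No condition on the relative heights of wells and saddles is needed. For two wells, (ii) says that the spectral gap is $(r(1,2)+r(2,1))(1+o(1))$.

\begin{example}
Let $\eta=0$, $\beta<1/2$ and $\kappa>1$. Then \ref{H2} holds with $n=2$. To see this, put $k(y,r)=\mathsf E\tanh(y+\sqrt r\,\mathsf g)$. For $y>0$ we have $2\partial_rk=\partial_y^2k<0$, because $\tanh''$ is odd and negative on $(0,\infty)$. A similar sign argument shows that $q$ increases on $(0,\infty)$. Hence $\fm'(z)\le\kappa\,\partial_yk<\fm(z)/z$ for $z>0$. Since $\fm'(0)=\kappa$, the critical points of $f$ are $0$ and $\pm z_*$ for one $z_*>0$, and they are nondegenerate. This persists in a small uniform field.

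In zero field $f_N$ is even. Theorem~\ref{T2} and \eqref{extremum} below give, in probability,
\[
\lambda_2=\frac{\omega_N(0)}{\pi}\sqrt{\frac{f''(z_*)}{\kappa(\kappa-1)}}\;e^{-N[f_N(0)-\min f_N]}\,(1+o(1)).
\]
By gauge symmetry, $\E\cR_t$ is here minus the derivative of $\E\nu_0(\sigma_1e^{t\cL_0}\sigma_1)$, the spin autocorrelation function of the zero-field SK model. For $\beta=0$ one finds $\omega_N(0)=\kappa-1$, the Curie--Weiss value.
\end{example}

\begin{remark}
Equation \eqref{GH} says that a deviation $e^{\omega t}$ of the magnetization creates a field $\kappa e^{\omega t}$ whose linear response reproduces the deviation. We do not prove that the deterministic sequence $\omega_N(s)$ converges, and the results do not need it. A physical derivation of the limiting zero-field autocorrelation function is given in \cite{Sz}.

By Proposition~\ref{Pland} and \eqref{extremum}, the barriers of $f_N$ differ from those of $f$ by $O(N^{-1/2})$ in probability. The free energy does fluctuate on this scale \cite{DK}, which is why the exponent in \eqref{rates} is written with $f_N$.
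\end{remark}

\subsection{Results on transition times}

Let $A_j=\{s_{j-1}<m\le s_j\}$ be the $j$-th well. Let $\mathbf P_j$ be the law of the dynamics at fixed disorder, started from $\mu(\cdot\mid A_j)$. Let $\tau_j$ be the exit time from $\Omega_j=\{z_{j-1}<m<z_{j+1}\}$, which is the first time the magnetization reaches a neighbouring minimum. Put $r_j=\sum_{|k-j|=1}r(j,k)$.

\begin{theorem}\label{T3}
Assume \ref{H1} and \ref{H2}, and let $n\ge2$. For each $j$, in probability,
\[
r_j\,\mathbf E_j\tau_j\to1,\qquad \sup_{t\ge0}\big|\mathbf P_j(r_j\tau_j>t)-e^{-t}\big|\to0 .
\]
\end{theorem}

\section{General tools for a semiclassical analysis on the hypercube}\label{S3}

From now on \ref{H1} and \ref{H2} are in force. When a point $x\in\R$ is fixed we write $\nu,\cL,\cE$ for $\nu_x,\cL_x,\cE_x$, and
\[
P_t=e^{t\cL},\qquad M=\sqrt N\,(m-\nu(m)),\qquad \cR_t=\cE(M,P_tM).
\]
At a local maximum of $f$ this agrees with the earlier definition of $\cR_t$. Put $\epsilon=N^{-2/5}$. The set
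\[
\cC=\{g:\ \|J\|\le3,\ \max|J_{ij}|\le\epsilon\}
\]
is convex, and $\Pb(\cC^c)\le e^{-cN^{1/5}}$.

\subsection{Commutation formulas and a matrix energy inequality}

Fix $x\in\R$ and $g\in\cC$. Cauchy's estimate on a unit disc gives $|\tanh^{(l)}h|\le C(l-1)!\cosh^{-2}h$ for $l\ge1$. Put $B^{(l)}_{ij}=(-2\sigma_j)^{l-1}J_{ij}^l$. Then $\|B^{(1)}\|\le3$, and for $l\ge2$ the row and column sums of $|B^{(l)}_{ij}|$ are at most $9\cdot2^{l-1}\epsilon^{l-2}$. Hence
\begin{equation}\label{Bsum}
\sum_l2^l\|B^{(l)}\|\le C,\qquad \sum_l2^l\max_{ij}|B^{(l)}_{ij}|\le C\epsilon .
\end{equation}
Taylor expansion at $h_i$ gives
\[
\Theta_{ij}:=\partial_jb_i=\sum_{l\ge1}\frac{\tanh^{(l)}h_i}{l!}B^{(l)}_{ij},
\]
a similar series for $\Theta'_{ij}:=\partial_j\theta_i$, and for $j\ne k$
\[
\partial_j\partial_kb_i=W_{ijk}:=\theta_i\sum_{l,l'\ge1}c_i^{ll'}B^{(l)}_{ij}B^{(l')}_{ik},\qquad |c_i^{ll'}|\le C2^{l+l'} .
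\]
We use the last series to define $W_{ijk}$ for $j=k$ as well. The matrices $\Theta$, $\Theta'$ and $(\Theta_{ij}/\theta_i)$ have operator norm $O(1)$ and entries $O(\epsilon)$. If $Y$ has zero diagonal, then for any matrix $B$
\begin{equation}\label{had}
\|B\circ Y\|_4\le\|B\circ Y\|_2\le N^{1/4}\max_{i\ne j}|B_{ij}|\,\|Y\|_4 .
\end{equation}
Define
\[
D_i=\diag_j\big(-2\sigma_j\Theta_{ij}/\theta_i\big),\qquad
\cS_i[V]_{jk}=4\sigma_j\sigma_kW_{ijk}V_{jk}/\theta_i .
\]
The map $\cS_i$ is a sum of left and right multiplications by diagonal matrices. By \eqref{Bsum}, and since $\epsilon^2\le N^{-3/4}$,
\begin{equation}\label{DS}
\Big\|\sum_iD_i^2\Big\|\le C,\qquad \|\cS_i[V]\|_4\le CN^{-3/4}\|V\|_4 .
\end{equation}

\begin{lemma}\label{Lcomm}
Let $X=\nabla\phi$ and $Y=\nabla^2\phi$. Then
\begin{align}
\nabla\cL\phi&=\cL X+\sum_i\theta_iD_i\partial_iX+(\Theta^{\top}-1)X,\label{comm1}\\
\nabla^2\cL\phi&=\cL Y+\sum_i\theta_i\big(D_i\partial_iY+\partial_iY\,D_i+\cS_i[\partial_iY]\big)+E,\label{comm2}
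\end{align}
where $\|E\|_4\le C(\|Y\|_4+|X|_4)$.
\end{lemma}

\begin{proof}
By \eqref{leib}, $\partial_j\cL\phi=\cL X_j-X_j+\sum_i\Theta_{ij}\,\iota_jX_i$ and $\iota_jX_i=X_i-2\sigma_j\partial_iX_j$. This is \eqref{comm1}. For $j\ne k$, two applications of \eqref{leib} give
\[
\partial_j\partial_k\cL\phi=\cL Y_{jk}-2Y_{jk}+\sum_i\big(\Theta_{ij}\,\iota_jY_{ik}+\Theta_{ik}\,\iota_kY_{ij}+W_{ijk}\,\iota_j\iota_kX_i\big).
\]
Insert
\[
\iota_jY_{ik}=Y_{ik}-2\sigma_j\partial_iY_{jk},\qquad
\iota_j\iota_kX_i=X_i-2\sigma_jY_{ij}-2\sigma_kY_{ik}+4\sigma_j\sigma_k\partial_iY_{jk}.
\]
We obtain \eqref{comm2}, with $E$ the off-diagonal part of
\[
-2Y+\Theta^\top Y+Y\Theta+\Big(\sum_iW_{ijk}(X_i-2\sigma_jY_{ij}-2\sigma_kY_{ik})\Big)_{jk}.
\]
The diagonal entries of all terms in \eqref{comm2} vanish. With $c^{ll'}=(\theta_ic_i^{ll'})_i$, the last matrix is the sum over $l,l'$ of
\[
B^{(l)\top}\diag(c^{ll'})\diag(X)B^{(l')}-2\diag(\sigma)(B^{(l)}\circ Y)^\top\diag(c^{ll'})B^{(l')}
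\]
and of a term like the second with the roles of $j$ and $k$ exchanged. Now use \eqref{Bsum} and \eqref{had}. Removing the diagonal at most doubles the norm.
\end{proof}

The terms $\partial_iY$ in \eqref{comm2} are third derivatives. The next lemma absorbs them in the dissipation of $\cL$.

\begin{lemma}\label{Lmat}
Let $U_t$ be a function on $\Sigma$ with values in the symmetric matrices of any size. Suppose that
\[
\partial_tU=\cL U+\sum_i\theta_i\big(D_i\partial_iU+\partial_iU\,D_i+\cS_i[\partial_iU]\big)+E,
\]
where the $D_i$ are symmetric and $D_i,\cS_i$ satisfy \eqref{DS}. Then
\[
\frac{d}{dt}\nu\big(\|U\|_4^4\big)\le C\nu\big(\|U\|_4^4+\|E\|_4^4\big).
\]
\end{lemma}

\begin{proof}
Let $U,U'$ be symmetric, with eigenpairs $(u,e_u)$ and $(u',e'_{u'})$. Then
\begin{align*}
\Tr\big((U^3-U'^3)(U-U')\big)&=\sum_{u,u'}(e_u\cdot e'_{u'})^2(u-u')^2(u^2+uu'+u'^2)\\
&\ge\tfrac12\Tr\big((U^2+U'^2)(U-U')^2\big).
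\end{align*}
Take $U'=\iota_iU$ and $V_i=\partial_iU$. The matrix $U^2+U'^2$ dominates both $U^2$ and $2V_i^2$, so
\[
\Tr\big(\partial_i(U^3)V_i\big)\ge\tfrac14\|UV_i\|_2^2+\tfrac12\|V_i\|_4^4 .
\]
Moreover $\nu(\Tr U^3\cL U)=-\sum_i\nu(\theta_i\Tr\partial_i(U^3)V_i)$ and $|\Tr U^3D_iV_i|\le\|U^2D_i\|_2\|UV_i\|_2$. Therefore $\frac14\frac d{dt}\nu(\|U\|_4^4)$ is at most the $\nu$-mean of
\[
\sum_i\theta_i\Big(2\|U^2D_i\|_2\|UV_i\|_2-\tfrac14\|UV_i\|_2^2+CN^{-3/4}\|U\|_4^3\|V_i\|_4-\tfrac12\|V_i\|_4^4\Big)+\|U\|_4^3\|E\|_4 .
\]
By Young's inequality the sum is at most $\sum_i(4\|U^2D_i\|_2^2+CN^{-1}\|U\|_4^4)$. This is at most $C\|U\|_4^4$ by \eqref{DS}.
\end{proof}

\subsection{Delocalization of the derivatives of the semigroup}

Fix $x\in\R$. Put $X_t=\nabla P_tM$ and $Y_t=\nabla^2P_tM$. Let $Z_t$ be the $N\times\binom N2$ matrix of the derivatives of $X_t$ with respect to $g$. Thus $X_0=N^{-1/2}(1,\dots,1)$, $Y_0=0$ and $Z_0=0$. A dot denotes differentiation in a direction $\dot g$ with $|\dot g|=1$. Then $\|\dot J\|_2\le\sqrt{2/N}$, and $\dot h=\dot J\sigma$ satisfies $|\dot h|\le\sqrt2$.

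\begin{proposition}\label{Pdeloc}
For $g\in\cC$ and $t\ge0$ we have $\max_\sigma|X_t|\le e^{Ct}$. Moreover
\[
\E\Big[\one_\cC\,\nu\big(|X_t|_4^4+\|Y_t\|_4^4+\|Z_t\|_4^4\big)\Big]\le\frac{Ce^{Ct}}N .
\]
\end{proposition}

\begin{proof}
{\it 1) The pointwise bound.} We have $\cL|X|^2=2X\cdot\cL X+2\sum_i(1-\sigma_ib_i)|\partial_iX|^2$ and $2(1-\sigma_ib_i)\ge\theta_i$. By \eqref{comm1} and \eqref{DS},
\[
(\partial_t-\cL)|X_t|^2\le C|X_t|^2+\sum_i\theta_i\big(2|D_iX_t||\partial_iX_t|-|\partial_iX_t|^2\big)\le C|X_t|^2 .
\]
The maximum principle gives the first claim.

\smallskip
Let $\bar\E$ be the expectation under the joint law $\Pb(dg\mid\cC)\,\nu(\sigma)$, and put
\[
\mathsf x(t)=\bar\E|X_t|_4^4,\qquad \mathsf y(t)=\bar\E\|Y_t\|_4^4,\qquad \mathsf z(t)=\bar\E\|Z_t\|_4^4 .
\]

{\it 2) The bound on $Y$.} Lemmas~\ref{Lcomm} and~\ref{Lmat} give $\mathsf y'\le C(\mathsf x+\mathsf y)$.

\smallskip
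{\it 3) The bound on $Z$.} The function $u_t=P_t(\sqrt Nm)$ has gradient $X_t$, and
\[
\partial_t\dot u=\cL\dot u+\sum_i\dot h_i\theta_iX_i .
\]
By \eqref{comm1},
\[
\partial_tZ=\cL Z+\sum_i\theta_iD_i\partial_iZ+(\Theta^\top-1)Z+E_1+E_2 ,
\]
where \eqref{leib} shows that the linear maps $E_1,E_2$ are given by
\[
(E_1\dot g)_j=\sum_i\dot h_i\big(\theta_iY_{ij}+\Theta'_{ij}X_i-2\sigma_j\Theta'_{ij}Y_{ij}\big),\qquad
(E_2\dot g)_j=\sum_i\dot J_{ij}\,\iota_j(\theta_iX_i).
\]
The map $\dot g\mapsto\dot h$ has norm at most $\sqrt2$. Hence $\|E_1\|_4\le C(\|Y\|_4+|X|_4)$ by \eqref{had}. By Cauchy--Schwarz and Step 1, $\|E_2\|\le\sqrt{2/N}\,e^{Ct}$. As $E_2$ has rank at most $N$, we get $\|E_2\|_4^4\le Ce^{Ct}/N$. Apply Lemma~\ref{Lmat} to $U=\left(\begin{smallmatrix}0&Z\\Z^\top&0\end{smallmatrix}\right)$, with $D_i\oplus0$ in place of $D_i$ and $\cS_i=0$. The result is
\[
\mathsf z'\le C\big(\mathsf x+\mathsf y+\mathsf z+e^{Ct}/N\big).
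\]

{\it 4) The bound on $X$.} Given $\sigma$, the disorder has density proportional to
\[
\one_\cC(g)\exp\big(-\tfrac12|g|^2+\tfrac12\,\sigma\cdot J\sigma-\log\cZ(x)\big).
\]
The set $\cC$ is convex, $\sigma\cdot J\sigma$ is linear in $g$, and $\log\cZ(x)$ is convex in $g$. By the Brascamp--Lieb inequality \cite{BL}, this law satisfies $\Var F\le\bar\E[|\nabla_gF|^2\mid\sigma]$. For centered $F$, applying this to $F$ and $F^2$ gives $\bar\E[F^4\mid\sigma]\le25\,\bar\E[|\nabla_gF|^4\mid\sigma]$. Put $\bar X=\bar\E[X_t\mid\sigma]$. Since $\sum_j|\nabla_gX_j|^4=\sum_j(ZZ^\top)_{jj}^2\le\|Z\|_4^4$, we obtain
\[
\mathsf x\le C\mathsf z+C\,\bar\E|\bar X|_4^4 .
\]
The conditional law is invariant under permutations of the sites which preserve $\eta$ and $\sigma$. Hence $\bar X_j$ depends on $j$ only through the pair $(\eta_j,\sigma_j)$. Also $|\bar X|\le e^{Ct}$. If each possible pair occurs at least $cN$ times, it follows that $|\bar X|_4^4\le Ce^{Ct}/N$.

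We claim that for small $c$ this condition fails with $\nu$-probability at most $e^{-cN}$, for every $g\in\cC$. Let $I$ be the set of sites with a given field value, and condition on the spins outside $I$. Start from any $\sigma$ and flip each spin in $I$ independently with probability $\delta$. The resulting product law has entropy at least $|I|\delta\log(1/\delta)$. The Hamiltonian of $\nu$ is multilinear, with gradient $O(\sqrt N)$ on $[-1,1]^N$, so its mean differs from its value at $\sigma$ by at most $C\delta N$. For small $\delta$, the Gibbs variational principle shows that $\sigma$ has conditional probability at most $e^{-2c_1N}$, for some $c_1>0$. For small $c$, at most $e^{c_1N}$ configurations on $I$ have fewer than $cN$ spins of one sign. This proves the claim, and therefore
\[
\mathsf x\le C\mathsf z+Ce^{Ct}/N .
\]

{\it Final step.} Steps 2--4 give $(\mathsf y+\mathsf z)'\le C(\mathsf y+\mathsf z)+Ce^{Ct}/N$. Gronwall's lemma concludes the proof.
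\end{proof}

Besides $\Gamma$ we need the form
\[
\tilde\Gamma(\phi,\phi')=\sum_i(1-\sigma_ib_i)\,\partial_i\phi\,\partial_i\phi',
\]
which appears in the chain rule for $\cL$. It also has $\nu$-mean $\cE(\phi,\phi')$. The following lemma is in the spirit of the second order Poincar\'e inequalities of \cite{Cha}.

\begin{lemma}\label{LGamma}
Let $g\in\cC\cap\cP$. Let $X,Y$ and $X',Y'$ be the gradients and Hessians of $\phi$ and $\phi'$. Then the $\nu$-variances of $\Gamma(\phi,\phi')$ and $\tilde\Gamma(\phi,\phi')$ are at most
\[
C\,\nu\Big(\big[\,|X|_4|X'|_4+|X|\,\|Y'\|_4+|X'|\,\|Y\|_4+\|Y\|_4\|Y'\|_4\big]^2\Big).
\]
\end{lemma}

\begin{proof}
Let $\vartheta_i$ be $\theta_i$ or $1-\sigma_ib_i$, and put $B_{ij}=\partial_j\vartheta_i$. Then $\|B\|\le C$, and the off-diagonal entries of $B$ are $O(\epsilon)$. By \eqref{leib},
\[
\partial_j\sum_i\vartheta_iX_iX_i'=\sum_iB_{ij}X_iX_i'+\sum_i(\vartheta_i-2\sigma_jB_{ij})\big(X_iY'_{ij}+X_i'Y_{ij}-2\sigma_jY_{ij}Y'_{ij}\big).
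\]
By \eqref{had} and $\sum_j(\sum_iY_{ij}^2)^2\le\|Y\|_4^4$, the Euclidean norm of this vector is at most $C$ times the bracket in the statement. Apply the Poincar\'e inequality for $\nu$.
\end{proof}

On $\cP$ the Poincar\'e inequality also gives
\begin{equation}\label{varH}
\Var_{\nu_z}\big(\tfrac12\sigma\cdot\dot J\sigma\big)\le2/\gamma,\qquad N\Var_{\nu_z}m\le1/\gamma\qquad\text{for all }z .
\end{equation}

\begin{lemma}\label{Lself}
The variance of $\cR_t$ under $\Pb$ is at most $Ce^{Ct}N^{-1/2}$.
\end{lemma}

\begin{proof}
We have $\cR_t=\nu(\Gamma(M,P_tM))$ and $\Gamma(M,P_tM)=N^{-1/2}\sum_i\theta_i(X_t)_i$. Hence
\[
\dot\cR_t=\Cov_\nu\big(\Gamma(M,P_tM),\tfrac12\sigma\cdot\dot J\sigma\big)+N^{-1/2}\sum_i\nu\big(\dot\theta_i(X_t)_i+\theta_i(Z_t\dot g)_i\big).
\]
On $\cC\cap\cP$, Lemma~\ref{LGamma}, \eqref{varH} and $|\dot\theta_i|\le|\dot h_i|$ give
\[
|\nabla_g\cR_t|^2\le C\nu\big(|X_t|_4^2+\|Y_t\|_4^2+\|Z_t\|_4^2\big)+Ce^{Ct}/N .
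\]
Off this event, Duhamel's formula gives the crude bound $|\nabla_g\cR_t|\le(1+t)N^C$. Now use the Gaussian Poincar\'e inequality and Proposition~\ref{Pdeloc}.
\end{proof}

\subsection{The random landscape}

\begin{proposition}\label{Pland}
Uniformly in $z\in\R$, we have $\E|f_N'(z)-f'(z)|^2\le C/N$.
\end{proposition}

\begin{proof}
We use the cavity method of \cite[Section 1.6]{Tal}. Let $Q_{kl}=\sigma^k\cdot\sigma^l/N$ be the overlaps of independent samples from $\nu_z$, and write $\langle\cdot\rangle$ for their average. Put $\bar q=\E\langle Q_{12}\rangle\in[0,1]$. On $\cP$ the thermal variances of $m$ and $Q_{12}$ are $O(1/N)$. By \eqref{varH}, the $g$-gradients of $\langle m\rangle$ and $\langle Q_{12}\rangle$ are then $O(N^{-1/2})$. Off $\cP$ they are bounded by a power of $N$. The Gaussian Poincar\'e inequality gives
\[
\E\big(\langle m\rangle-\E\langle m\rangle\big)^2+\E\big\langle(Q_{12}-\bar q)^2\big\rangle\le C/N .
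\]
Fix a site $i$ and $t\in[0,1]$. In the Hamiltonian of $\nu_z$ replace $\sigma_i(J\sigma)_i$ by
\[
\sigma_i\big(\sqrt t\,(J\sigma)_i+\sqrt{1-t}\,\beta\sqrt{\bar q}\,\mathsf g\big),
\]
and call the resulting average $\langle\cdot\rangle_t$. Let $F$ be a function of two samples. By Gaussian integration by parts, $\frac d{dt}\E\langle F\rangle_t$ is a linear combination, with bounded coefficients, of the terms
\[
\E\big\langle F\sigma_i^k\sigma_i^l\big(Q_{kl}-\sigma_i^k\sigma_i^l/N-\bar q\big)\big\rangle_t,\qquad 1\le k<l\le4 .
\]
For $F=(Q_{12}-\bar q)^2$ the derivative is at most $C\E\langle F\rangle_t$ in modulus. Hence $\E\langle(Q_{12}-\bar q)^2\rangle_t\le C/N$ for all $t$. For $F=\sigma_i^1$ and $F=\sigma_i^1\sigma_i^2$ the derivative is therefore $O(N^{-1/2})$.

At $t=0$ we have $\langle\sigma_i\rangle_0=\tanh(\beta\sqrt{\bar q}\,\mathsf g+\eta_i+\kappa z)$. Averaging over $i$ shows that $\bar q$ solves the first equation in \eqref{RS} up to $O(N^{-1/2})$. By the contraction property, $\bar q=q(z)+O(N^{-1/2})$. It follows that $\E\langle m\rangle=\fm(z)+O(N^{-1/2})$.
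\end{proof}

Put $T=\sqrt{\log N}$, so that $e^{CT}=N^{o(1)}$. Given $K$, we call the disorder \emph{typical} if $g\in\cC\cap\cP$ and if at each critical point $x$ of $f$
\begin{gather}
|f_N'(z)-f'(z)|\le KN^{-1/2}\big(1+\sqrt N|z-x|\big)^{2/3}\qquad\text{for all }z\in\R,\label{typ1}\\
\int_0^T\nu\big(|X_t|_4^4+\|Y_t\|_4^4\big)\,dt\le N^{-9/10},\qquad
\int_0^T|\cR_t-\E\cR_t|\,dt\le N^{-1/5}.\label{typ2}
\end{gather}
By Proposition~\ref{Pdeloc} and Lemma~\ref{Lself}, \eqref{typ2} holds with probability tending to one. By Proposition~\ref{Pland}, the probability that \eqref{typ1} fails at some point $x+k/\sqrt N$, $k\in\mathbb Z$, is at most $CK^{-2}\sum_k(1+|k|)^{-4/3}$. On $\cP$ the function $f_N''-f''$ is bounded, which extends the estimate to all $z$ after an increase of $K$. Thus for every $\varepsilon>0$ there is $K$ such that, for large $N$, the disorder is typical with probability at least $1-\varepsilon$.

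It therefore suffices to prove the assertions about $\lambda_k$ and $\tau_j$ along every sequence of typical disorders, for every $K$. \emph{From now on we fix such a sequence}, and constants may depend on $K$. Passing to subsequences, we may assume that any given bounded sequence of numbers converges.

\subsection{A central limit theorem}

Let $x$ be a critical point of $f$. We call $\phi$ \emph{admissible} if
\[
\phi=w_0M+\int_0^Tw(t)P_tM\,dt
\]
with $w_0$ and $w$ bounded uniformly in $N$. By Proposition~\ref{Pdeloc} and \eqref{typ2},
\begin{equation}\label{adm}
\max_\sigma|\nabla\phi|\le N^{o(1)},\qquad \nu\big(|\nabla\phi|_4^4+\|\nabla^2\phi\|_4^4\big)\le N^{-4/5}.
\end{equation}
In particular $\sum_i|\partial_i\phi|^3\le|\nabla\phi|\,|\nabla\phi|_4^2$ tends to $0$ in $L^2(\nu)$. By Lemma~\ref{LGamma}, for admissible $\phi$ and $\phi'$,
\begin{equation}\label{conc}
\Gamma(\phi,\phi')-\cE(\phi,\phi')\to0,\qquad \tilde\Gamma(\phi,\phi')-\cE(\phi,\phi')\to0\qquad\text{in }L^2(\nu).
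\end{equation}

\begin{proposition}\label{PCLT}
Let $\omega$ stay in a compact subset of $(0,\infty)$, and put $\xi=\int_0^Te^{-\omega t}P_tM\,dt$.
\begin{itemize}
\item[(i)] All moments of $M$ and $\cL M$ under $\nu$ are bounded, and $\nu(M^2)\ge c$.
\item[(ii)] Along any subsequence on which its covariance matrix converges, the law of $(M,\xi)$ under $\nu$ converges to the centered Gaussian law with the limiting covariance.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Both functions are centered, and by \eqref{comm1} their gradients are uniformly bounded. For such a function $\phi$, the Poincar\'e inequality applied to $\phi^k$ gives
\[
\nu(\phi^{2k})\le\nu(\phi^k)^2+C_k\,\nu\big((|\phi|+C)^{2k-2}\big).
\]
The moment bounds follow by induction. Since $\sum_ih_i^2\le CN$, we have $\cE(M,M)=N^{-1}\sum_i\nu(\theta_i)\ge c$. Now use $\cE(M,M)^2\le\nu(M^2)\,\nu((\cL M)^2)$.

(ii) Let $F=c_1M+c_2\xi$ with real $c_1,c_2$. Put
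\[
w(t)=c_1+c_2\int_0^te^{-\omega u}du,\qquad \hat F=\int_0^Tw(t)P_tM\,dt .
\]
Then $\hat F$ is admissible and $-\cL\hat F=F-w(T)P_TM$. The last term tends to $0$ in $L^2(\nu)$ by the spectral gap. By Taylor's formula, \eqref{adm} and \eqref{conc}, locally uniformly in $u\in\R$,
\begin{align*}
\nu(Fe^{\mathrm iuF})=\nu\big(\Gamma(\hat F,e^{\mathrm iuF})\big)+o(1)
&=\mathrm iu\,\nu\big(\Gamma(\hat F,F)e^{\mathrm iuF}\big)+o(1)\\
&=\mathrm iu\,\nu(F^2)\,\nu(e^{\mathrm iuF})+o(1).
\end{align*}
Integrating this differential equation gives $\nu(e^{\mathrm iuF})=e^{-u^2\nu(F^2)/2}+o(1)$.
\end{proof}

\subsection{Laplace asymptotics}

By \ref{H2}, $|f'(z)|$ is at least $c$ times the distance from $z$ to the critical points. Integrating \eqref{typ1} gives
\begin{equation}\label{growth}
N\big(f_N(z')-f_N(z)\big)\ge cN(z'-z)^2-C
\end{equation}
whenever $z'\in[s_{j-1},s_j]$ and $z$ lies between $z_j$ and $z'$. For a critical point $x$ put
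\[
a=\sqrt N\big(\nu_x(m)-x\big),\qquad v=\frac1\kappa\Big(1-\frac{f''(x)}\kappa\Big).
\]
By \eqref{typ1}, $a$ is bounded. Let $I_j=(s_{j-1},s_j]$, and define the weights
\[
w_j=\frac{e^{-Nf_N^*(z_j)}}{\cZ}\sqrt{\frac{\kappa}{f''(z_j)}},\qquad
A_j^\pm=\{0\le\pm(m-z_j)\le N^{-1/2}\}.
\]

\begin{proposition}\label{PLap}
At each critical point $x$ we have $\nu(M^2)\to v>0$ and
\begin{equation}\label{extremum}
Nf_N^*(x)=Nf_N(x)-\frac{\kappa^2a^2}{2f''(x)}+o(1).
\end{equation}
Moreover
\begin{equation}\label{mass}
\mu(A_j)=(1+o(1))\,w_j,\qquad \mu(A_j^\pm)\ge c\,\varpi(I_j),
\end{equation}
and for every fixed $R$ and $j<n$
\begin{equation}\label{window}
\mu\big(|m-s_j|\le R/\sqrt N\big)\le e^{-cN}\min\{w_j,w_{j+1}\}.
\end{equation}
\end{proposition}

\begin{proof}
The exponential tilts of $\nu$ by $M$ are measures $\nu_z$. So \eqref{varH} gives $\nu(e^{uM})\le e^{u^2/(2\gamma)}$ for all $u$. Together with Proposition~\ref{PCLT} this shows that, locally uniformly in $u$,
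\begin{align*}
N\big(f_N(x+u/\sqrt N)-f_N(x)\big)&=-\kappa au+\tfrac\kappa2u^2-\log\nu(e^{\kappa uM})\\
&=-\kappa au+\tfrac\kappa2\big(1-\kappa\nu(M^2)\big)u^2+o(1).
\end{align*}
By \eqref{typ1}, the left side differs from $\frac12f''(x)u^2$ by at most $K(1+|u|)^{5/3}+o(1)$. Letting $N\to\infty$ and then $u\to\infty$ shows that $v$ is the only limit point of $\nu(M^2)$. It is positive by Proposition~\ref{PCLT}(i). By \eqref{growth}, the extremum which defines $f_N^*(x)$ is attained within $O(N^{-1/2})$ of $x$. This gives \eqref{extremum}.

By \eqref{HS}, for all $z$ and $R$,
\[
\mu\big(|m-z|\le R/\sqrt N\big)\le e^{\kappa R^2/2}\Lambda(z).
\]
With \eqref{growth} this proves \eqref{window}. Summing the same bound with $R=1$ over a grid of spacing $N^{-1/2}$ gives
\[
\mu\big(A_j\cap\{|m-z_j|>R/\sqrt N\}\big)\le Ce^{-cR^2}\Lambda(z_j).
\]
On the rest of $A_j$ we use \eqref{HS} at $z_j$, where the density is $\Lambda(z_j)e^{\kappa(M+a)^2/2}$, and the central limit theorem. If $M$ is a centered Gaussian variable with variance $v<1/\kappa$, the mean of $e^{\kappa(M+a)^2/2}$ is
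\[
(1-\kappa v)^{-1/2}\exp\frac{\kappa a^2}{2(1-\kappa v)} .
\]
Letting $R\to\infty$ and using \eqref{extremum} gives the first claim in \eqref{mass}. The same argument gives $\mu(A_j^\pm)\ge c\Lambda(z_j)$. Finally $\varpi(I_j)\le C\Lambda(z_j)$ by \eqref{growth}.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S4}

The lower bound comes from a Poincar\'e inequality inside the wells.

\begin{proposition}\label{Prough}
For every $\phi:\Sigma\to\R$,
\[
\sum_{j=1}^n\int_{I_j}\nu_z\big((\phi-\nu_{z_j}(\phi))^2\big)\,\varpi(dz)\le C\,\cE_\mu(\phi).
\]
\end{proposition}

\begin{proof}
Put $u(z)=\nu_z(\phi)$. Then $u'=\kappa N\Cov_{\nu_z}(\phi,m)$, so $|u'|^2\le CN\Var_{\nu_z}\phi$ by \eqref{varH}. For $z'\in I_j$, \eqref{growth} gives
\[
|u(z')-u(z_j)|\,\Lambda(z')^{1/2}\le C\int_{I_j}e^{-cN(z'-z)^2}|u'(z)|\,\Lambda(z)^{1/2}\,dz .
\]
By Young's convolution inequality,
\[
\int_{I_j}|u-u(z_j)|^2\,d\varpi\le\frac CN\int_{I_j}|u'|^2\,d\varpi\le C\int_{I_j}\Var_{\nu_z}\phi\;\varpi(dz).
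\]
The left side in the statement is thus at most $C\int\Var_{\nu_z}\phi\,d\varpi\le C\int\cE_z(\phi,\phi)\,d\varpi$. Under the joint law of $(\sigma,z)$, the last integral is the sum over $i$ of the mean conditional variance of $\phi$ given $z$ and $(\sigma_k)_{k\ne i}$. Dropping $z$ from the conditioning can only increase it, and gives $\cE_\mu(\phi)$.
\end{proof}

For $\Omega\subset\Sigma$ let $L_\Omega$ be the generator of the dynamics killed on leaving $\Omega$.

\begin{corollary}\label{Crough}
Suppose that for all but $l$ indices $j$, the complement of $\Omega$ contains $A_j^+$ or $A_j^-$. Then the $(l+1)$-th eigenvalue of $-L_\Omega$ is at least $c$.
\end{corollary}

\begin{proof}
Let $\phi$ vanish outside $\Omega$, and suppose that $\nu_{z_j}(\phi)=0$ for the $l$ exceptional indices. For any other index, $\phi$ vanishes on $A_j^+$ or $A_j^-$. Given $\sigma$ in this set, $z$ lies in $I_j$ with probability at least $1/2$. Hence Proposition~\ref{Prough} and \eqref{mass} give
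\[
c\,\varpi(I_j)\,\nu_{z_j}(\phi)^2\le\nu_{z_j}(\phi)^2\int_{I_j}\nu_z(\phi=0)\,\varpi(dz)\le C\cE_\mu(\phi).
\]
A second application of Proposition~\ref{Prough} gives $\mu(\phi^2)\le C\cE_\mu(\phi)$. The Max-Min principle concludes the proof.
\end{proof}

Taking $\Omega=\Sigma$ and $l=n$ gives $\lambda_{n+1}\ge c$. For the upper bound let $\phi=\sum_ju_j\one_{A_j}$. By \eqref{mass} and \eqref{window},
\[
\cE_\mu(\phi)\le N\sum_{j<n}(u_{j+1}-u_j)^2\,\mu\big(|m-s_j|\le2/N\big)\le e^{-cN}\mu(\phi^2).
\]
These functions form a space of dimension $n$, so $\lambda_n\le e^{-cN}$. This proves Theorem~\ref{T1}. \qed

\section{Proof of Theorems~\ref{T2} and~\ref{T3}}\label{S5}

\subsection{General strategy}

We first prove Theorem~\ref{T2}(i). Fix a local maximum $s$, and take $x=s$ in the notation of Section~\ref{S3}. Then $d=\kappa v-1>0$. Let $\varrho$ be the spectral measure of $M$ for $-\cL$, averaged over the disorder. Equation \eqref{GH} reads
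\[
\kappa\int\frac{y}{\omega+y}\,\varrho(dy)=1 .
\]
By Proposition~\ref{PLap}, $\nu(M^2)\to v$ in probability. Moreover $\nu(M^2)\le1/\gamma$ on $\cP$, and $\nu(M^2)\le N$ always. So $\varrho$ has total mass $v+o(1)$, and $\varrho([0,\gamma))=o(1)$. Its first moment is $\E\cR_0\le1$. The left side therefore decreases strictly from $\kappa v+o(1)>1$ to $0$, and there is exactly one solution. The support property and Jensen's inequality give
\[
\frac{\kappa v\gamma}{\omega_N+\gamma}-o(1)\le1\le\frac{\kappa v}{\omega_Nv+1}+o(1),
\]
which are the bounds in (i).

For part (ii) we use a version for several eigenvalues of the abstract estimate in \cite[Section 5.1]{DG}, which goes back to \cite{DGLP}.

\begin{lemma}\label{LRitz}
Let $S\ge0$ be a symmetric operator on a Euclidean space, with eigenvalues $\lambda_1\le\lambda_2\le\dots$. Let $\mathcal V$ be a subspace of dimension $l$. Suppose that $\lambda_{l+1}\ge c>\delta$ and that $\|S\psi\|^2\le\delta\langle S\psi,\psi\rangle$ on $\mathcal V$. Then the min-max values $\hat\lambda_1\le\dots\le\hat\lambda_l$ of the Rayleigh quotient on $\mathcal V$ satisfy
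\[
(1-\delta/c)\,\hat\lambda_k\le\lambda_k\le\hat\lambda_k .
\]
\end{lemma}

\begin{proof}
The upper bound is the Max-Min principle. Let $\Pi$ be the projector onto the first $l$ eigenvectors. For $\psi\in\mathcal V$ we have $\langle S(1-\Pi)\psi,\psi\rangle\le\|S\psi\|^2/c$. Hence
\[
\langle S\Pi\psi,\Pi\psi\rangle\ge(1-\delta/c)\langle S\psi,\psi\rangle .
\]
If $\Pi\psi=0$, it follows that $0=\langle S\psi,\psi\rangle\ge c\|\psi\|^2$. So $\Pi$ maps $\mathcal V$ bijectively onto the range of $\Pi$. It multiplies Rayleigh quotients by at least $1-\delta/c$, because $\|\Pi\psi\|\le\|\psi\|$.
\end{proof}

The space $\mathcal V$ will be spanned by the constants and by one quasimode for each saddle.

\subsection{Definition of the quasimode}

We keep $s$ fixed and write $\omega=\omega_N(s)$. The reaction coordinate is
\[
\zeta=\xi+\frac a\omega,\qquad \xi=\int_0^Te^{-\omega t}P_tM\,dt .
\]
We have $(\omega-\cL)\xi=M-e^{-\omega T}P_TM$. By \eqref{GH}, \eqref{typ2} and $0\le\cR_t\le1$, we also have $\cE(M,\xi)=\int_0^Te^{-\omega t}\cR_t\,dt\to1/\kappa$. Thus
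\begin{equation}\label{xi}
\cL\xi=\omega\xi-M+o(1)\ \text{ in }L^2(\nu),\qquad \kappa\,\cE(M,\xi)=1+o(1).
\end{equation}
Put $\alpha=\cE(\xi,\xi)$, $v_1=\nu(M\xi)$ and $v_2=\nu(\xi^2)$. Pairing the first relation with $M$ and with $\xi$ gives
\begin{equation}\label{cov}
\kappa\omega v_1=d+o(1),\qquad \omega v_2+\alpha=v_1+o(1).
\end{equation}
These quantities are bounded. By Cauchy--Schwarz, $\alpha\ge\cE(M,\xi)^2\ge c$. We may assume that $a,\omega,\alpha,v_1,v_2$ converge, and we use the same letters for their limits.

Let $\Phi$ be the distribution function of the centered Gaussian law with variance $\alpha/\omega$. It satisfies
\begin{equation}\label{Phi}
\omega\zeta\,\Phi'(\zeta)+\alpha\,\Phi''(\zeta)=0 .
\end{equation}
Take a smooth function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. For $R\ge1$ define
\[
\psi=\Psi(M,\xi):=\chi(M/R)\,\Phi(\zeta)+\big(1-\chi(M/R)\big)\one_{\{M>0\}} .
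\]
The function $\Psi$ takes values in $[0,1]$, and its derivatives of each order are bounded uniformly in $N$. Both $\nabla\psi$ and $L\psi$ vanish outside the window $\{|M|\le2R+1\}$. We will let $N\to\infty$ first and $R\to\infty$ afterwards.

\subsection{Quasimode estimates}

Define the conductance of the saddle by
\[
\mathsf c(s)=\frac{\omega_N(s)}{2\pi}\,\frac{e^{-Nf_N^*(s)}}{\cZ}\sqrt{\frac\kappa{|f''(s)|}} .
\]

\begin{proposition}\label{PQ}
There are numbers $\delta(R)$, tending to $0$ as $R\to\infty$, such that
\[
\limsup_{N\to\infty}\Big|\frac{\cE_\mu(\psi)}{\mathsf c(s)}-1\Big|\le\delta(R),\qquad
\limsup_{N\to\infty}\frac{\mu\big((L\psi)^2\big)}{\mathsf c(s)}\le\delta(R).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T2}(ii)]
Let $\psi_j$ be the quasimode of $s_j$. For $u\in\R^n$ put
\[
\psi^u=u_1+\sum_{j<n}(u_{j+1}-u_j)\psi_j .
\]
Outside the windows, $\psi^u=u_j$ on $A_j$. In the window of $s_j$ it lies between $u_j$ and $u_{j+1}$. By \eqref{mass} and \eqref{window}, uniformly in $u$,
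\[
\mu\big((\psi^u)^2\big)=(1+o(1))\sum_jw_ju_j^2 .
\]
The windows are disjoint, so Proposition~\ref{PQ} gives, uniformly in $u$,
\begin{gather*}
\cE_\mu(\psi^u)=\big(1+O(\delta(R))+o(1)\big)\sum_{j<n}\mathsf c(s_j)(u_{j+1}-u_j)^2,\\
\mu\big((L\psi^u)^2\big)\le\big(C\delta(R)+o(1)\big)\cE_\mu(\psi^u).
\end{gather*}
The rates \eqref{rates} are $r(j,j+1)=\mathsf c(s_j)/w_j$ and $r(j+1,j)=\mathsf c(s_j)/w_{j+1}$. So the $\ell_k$ are the min-max values of
\[
\sum_{j<n}\mathsf c(s_j)(u_{j+1}-u_j)^2\Big/\sum_jw_ju_j^2 .
\]
Lemma~\ref{LRitz} and $\lambda_{n+1}\ge c$ give $\limsup|\lambda_k/\ell_k-1|\le C\delta(R)$ for $2\le k\le n$. Let $R\to\infty$.
\end{proof}

\subsection{Proof of the quasimode estimates}

We write $\Psi_1,\Psi_2$ for the derivatives of $\Psi$ in $M$ and $\xi$. The symbol $\mathsf E$ denotes expectation under the Gaussian limit law of $(M,\xi)$ from Proposition~\ref{PCLT}. In the window, by \eqref{HS},
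\[
d\mu=\Lambda(s)\,e^{\kappa(M+a)^2/2}\,d\nu,
\]
and the exponential factor is bounded for fixed $R$.

\medskip
{\it 1) A Gaussian computation.} Put $\mathcal W=\exp\big(\frac\kappa2(M+a)^2-\frac\omega\alpha\zeta^2\big)$. We claim that
\begin{equation}\label{gauss}
\mathsf E\,\mathcal W=d^{-1/2}e^{-\kappa a^2/(2d)},\qquad \mathsf E\,\mathcal W^p<\infty\ \text{ for some }p>1 .
\end{equation}
Let $\mathsf V=\left(\begin{smallmatrix}v&v_1\\v_1&v_2\end{smallmatrix}\right)$, which may be singular, and let
\[
\mathsf B=1+\mathsf V^{1/2}\diag(-\kappa,2\omega/\alpha)\mathsf V^{1/2}.
\]
By \eqref{cov},
\[
\det\mathsf B=(1-\kappa v)\Big(1+\frac{2\omega v_2}\alpha\Big)+\frac{2\kappa\omega v_1^2}\alpha
=-d\Big(\frac{2v_1}\alpha-1\Big)+\frac{2dv_1}\alpha=d .
\]
The matrix $\mathsf B$ has at most one eigenvalue below $1$. Since $d>0$, it is positive definite. This proves \eqref{gauss} for $a=0$, and the second claim for all $a$.

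For general $a$, shift $(M,\xi)$ by $\mathsf V(-\kappa a/d,0)^\top=(-\kappa av/d,\,-a/\omega)^\top$. This turns $\zeta$ into $\xi$ and $M+a$ into $M-a/d$. It produces the Cameron--Martin factor $\exp(\kappa aM/d-\kappa^2a^2v/(2d^2))$. The linear terms cancel, and the constant terms add up to $-\kappa a^2/(2d)$. This proves \eqref{gauss}.

By \eqref{extremum} and $|f''(s)|=\kappa d$ we conclude that
\begin{equation}\label{cond}
\mathsf c(s)=(1+o(1))\,\Lambda(s)\,\frac\omega{2\pi}\,\mathsf E\,\mathcal W .
\end{equation}

\medskip
{\it 2) The cutoff error.} Put
\[
G=\Big(\big(\Phi(\zeta)-\one_{\{M>0\}}\big)^2+\Phi'(\zeta)^2\Big)\one_{\{R\le|M|\le2R\}} .
\]
The quantities $\Psi_1^2$, $\Psi_{11}^2$, $\Psi_{12}^2$ and $|\Psi_1\Psi_2|$ are at most $CG$, with $C$ independent of $R$. We claim that
\begin{equation}\label{cut}
\mathsf E\big[(e^{\kappa(M+a)^2/2}G)^p\big]\to0\qquad\text{as }R\to\infty .
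\end{equation}
With $A=p\omega/\alpha$, the Gaussian tail bound gives
\[
G^p\le C\big(e^{-A\zeta^2}+\one_{\{M\zeta\le0\}}\big)\one_{\{|M|\ge R\}} .
\]
Given $M$, the variable $\zeta$ is Gaussian with a constant variance $\varsigma^2\ge0$ and mean $\bar\zeta=v_1M/v+a/\omega$. Since $v_1>0$, this mean has the sign of $M$ when $|M|\ge R$ and $R$ is large. In that case
\[
\mathsf P(M\zeta\le0\mid M)\le e^{-\bar\zeta^2/(2\varsigma^2)}\le\exp\Big(-\frac{A\bar\zeta^2}{1+2A\varsigma^2}\Big)=\sqrt{1+2A\varsigma^2}\;\mathsf E\big[e^{-A\zeta^2}\mid M\big],
\]
where the first bound is read as $0$ if $\varsigma=0$. So the expectation in \eqref{cut} is at most $C\,\mathsf E[\mathcal W^p\one_{\{|M|\ge R\}}]$, which tends to $0$ by \eqref{gauss}.

\medskip
{\it 3) The Dirichlet form.} Taylor's formula gives
\begin{equation}\label{taylor}
\partial_i\psi=\Psi_1\partial_iM+\Psi_2\partial_i\xi+O\big(|\partial_iM|^2+|\partial_i\xi|^2\big).
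\end{equation}
In the window, the shift \eqref{shift} of the local field is $\kappa(M+a)/\sqrt N+O(1/N)$. It changes $\theta_i$ by $O(N^{-1/2})$. By \eqref{adm} and \eqref{conc},
\[
\frac{\cE_\mu(\psi)}{\Lambda(s)}=\nu\Big(e^{\kappa(M+a)^2/2}\big[\Psi_1^2\,\cE(M,M)+2\Psi_1\Psi_2\,\cE(M,\xi)+\alpha\Psi_2^2\big]\Big)+o(1).
\]
The integrand is bounded. We have $\alpha\Psi_2^2=\frac\omega{2\pi}\chi(M/R)^2e^{-\omega\zeta^2/\alpha}$, and the other two terms in the bracket are $O(G)$. By Proposition~\ref{PCLT}, every limit point of the left side equals
\[
\frac\omega{2\pi}\,\mathsf E\big[\chi(M/R)^2\,\mathcal W\big]+O\big(\mathsf E[e^{\kappa(M+a)^2/2}G]\big).
\]
The first estimate of Proposition~\ref{PQ} follows from \eqref{cond} and \eqref{cut}.

\medskip
{\it 4) The residual.} Expanding $\tanh$ in \eqref{shift} shows that in the window
\[
L\psi=\cL\psi+\kappa(M+a)\,\Gamma(M,\psi)+O\big(N^{-1/2}|\nabla\psi|\big).
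\]
Since $\cL=\sum_i\frac12(1-\sigma_ib_i)(\iota_i-1)$, Taylor's formula gives
\begin{multline*}
\cL\psi=\Psi_1\cL M+\Psi_2\cL\xi+\Psi_{11}\tilde\Gamma(M,M)+2\Psi_{12}\tilde\Gamma(M,\xi)+\Psi_{22}\tilde\Gamma(\xi,\xi)\\
+O\Big(\sum_i\big(|\partial_iM|^3+|\partial_i\xi|^3\big)\Big).
\end{multline*}
Now use \eqref{adm}, \eqref{conc}, \eqref{xi} and \eqref{taylor}. In the window, up to an error which tends to $0$ in $L^2(\nu)$,
\begin{multline*}
L\psi=\big(\omega\xi-M+(M+a)\big)\Psi_2+\alpha\Psi_{22}\\
+\big(\cL M+\kappa(M+a)\cE(M,M)\big)\Psi_1+\cE(M,M)\Psi_{11}+\tfrac2\kappa\Psi_{12}.
\end{multline*}
The first line on the right is $\omega\zeta\Psi_2+\alpha\Psi_{22}$, which vanishes by \eqref{Phi}. This is the cancellation for which $\omega$ was chosen. The square of the second line is at most $CG(1+|M|+|\cL M|)^2$. By H\"older's inequality and Proposition~\ref{PCLT},
\[
\limsup_{N\to\infty}\frac{\mu((L\psi)^2)}{\Lambda(s)}\le C\,\mathsf E\big[(e^{\kappa(M+a)^2/2}G)^p\big]^{1/p},
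\]
with $C$ independent of $R$. The second estimate of Proposition~\ref{PQ} follows from \eqref{cond} and \eqref{cut}. \qed

\subsection{Proof of Theorem~\ref{T3}}

Write $A=A_j$, $\Omega=\Omega_j$, $\tau=\tau_j$ and $B=\Omega\setminus A$. Norms and scalar products are those of $L^2(\mu)$. By Corollary~\ref{Crough}, the second eigenvalue of $-L_\Omega$ and the first eigenvalue of $-L_B$ are at least $c$.

Let $\psi=\psi^u$, with $u$ the $j$-th unit vector. It is supported in $\Omega$, and $\|L_\Omega\psi\|\le\|L\psi\|$. Apply Lemma~\ref{LRitz} with $l=1$ and let $R\to\infty$. This shows that the first eigenvalue $\lambda$ of $-L_\Omega$ satisfies $\lambda/r_j\to1$.

Let $\Pi$ be the corresponding projector. For fixed $R$ we have $\|(1-\Pi)\psi\|^2\le\cE_\mu(\psi)/c=o(w_j)$, and $\|\psi-\one_A\|^2=o(w_j)$ by \eqref{window}. Hence $\|(1-\Pi)\one_A\|^2=o(\mu(A))$. Uniformly in $t\ge0$,
\begin{equation}\label{inA}
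\mathbf P_j(\tau>t,\ \sigma_t\in A)=\frac{\langle\one_A,e^{tL_\Omega}\one_A\rangle}{\mu(A)}=(1+o(1))\,e^{-\lambda t}.
\end{equation}

By reversibility, $\mu(A)\,\mathbf P_j(\tau>t,\,\sigma_t\in B)$ is at most the probability that the stationary dynamics starts in $B$ and first leaves $B$ by a jump into $A$. Then either it stays in $B$ up to time $N^2$, or it jumps into $A$ before that time. The first event has probability at most $e^{-cN^2}$. By \eqref{window}, the expected number of jumps into $A$ before time $N^2$ is at most $N^3e^{-cN}w_j$. Every configuration has $\mu$-mass at least $e^{-CN}$, so $\mathbf P_j(\tau>t,\,\sigma_t\in B)\le e^{-cN}$ for all $t$. The spectral theorem also gives $\mathbf P_j(\tau>t)\le\mu(A)^{-1/2}e^{-\lambda t}$. Together with \eqref{inA},
\[
\mathbf P_j(\tau>t)=(1+o(1))\,e^{-\lambda t}+O\big(\min\{e^{-cN},\,e^{CN-\lambda t}\}\big).
\]
The last term is uniformly small, and its integral over $t\ge0$ is $O(Ne^{-cN}/\lambda)$. Both claims of Theorem~\ref{T3} follow. \qed

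\end{document}
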